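\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Example}{Example}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\exc}{exc}

\begin{document}

\title[On path-by-path uniqueness and stochastic flows]{On path-by-path uniqueness and stochastic flows for a multidimensional SDE with Borel or $L^d$ drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat a $d$-dimensional SDE with additive Brownian noise as an ordinary integral equation for a fixed trajectory of the noise. For an arbitrary Borel drift we prove that, almost surely, two different solutions along which the drift is square integrable never meet, whatever their initial data and whether or not they are adapted. For a time-independent drift in the critical space $L^d$, $d\geq3$, we prove that almost surely exactly one solution passes through every point of space-time, with no extra condition on the solution. These solutions form a flow of Sobolev differentiable homeomorphisms.
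\end{abstract}

\maketitle

\section*{Introduction}
The subject of this paper is the equation
\begin{equation}\label{eq_main}
X_t=X_s+\int_s^t a(r,X_r)\,dr+w_t-w_s,
\end{equation}
where $(w_t)_{0\leq t\leq1}$ is a Wiener process in $\R$ and $a:[0,1]\times\R\to\R$ is a Borel mapping. It contains no stochastic integral, so it makes sense for each trajectory of $w$ separately.

For bounded $a$ there is a unique strong solution \cite{Ver}, and it is weakly differentiable in the initial point \cite{MNP}; see \cite{FF} for unbounded drifts. Aryasova and Pilipenko \cite{AP} identified the derivative when $\nabla a$ is a measure of Kato's class. It solves a linear equation driven by the additive functional $\int\nabla a(X_r)dr$, and it is controlled by the total variation of that functional.

These results concern adapted solutions. Whether the flow that they form accounts for \emph{all} solutions of \eqref{eq_main} is the question of path-by-path uniqueness, a property strictly stronger than pathwise uniqueness \cite{SW}. Davie \cite{Davie} proved it for bounded drifts, and Shaposhnikov \cite{Sh} derived it from the regularity of the flow. The most general result known to us is due to Anzeletti, L\^e and Ling \cite{ALL}. It covers $a\in L^q_tL^p_x$ with $p,q\in(2,\infty)$ and $d/p+2/q<1$. The recent extensions to multiplicative and to fractional noise \cite{HL,BLM} also stay in the subcritical range.

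For time-independent drifts the critical space is $L^d$. Strong well-posedness in it is a theorem of Krylov \cite{K21}. Strong solutions and flows for critical and form-bounded drifts were constructed in \cite{RZ,KM,LZ}. Path-by-path statements for critical drifts were obtained in \cite{BFGM}, but only for diffuse initial data and within a class of families of solutions whose distributions have densities.

Our aim is to describe all solutions of \eqref{eq_main} beyond the subcritical range. We prove two theorems.
\begin{itemize}
\item For \emph{every} Borel drift, path-by-path uniqueness holds among the solutions of finite energy $\int|a(r,X_r)|^2dr$. It holds forward and backward in time and for all initial data at once, and the dependence on the data is H\"older continuous (Theorem \ref{Th_energy}).
\item For $a\in L^d(\R)$, $d\geq3$, path-by-path uniqueness holds among all solutions, and these form a flow of Sobolev differentiable homeomorphisms (Theorem \ref{Th_Ld}).
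\end{itemize}
The second theorem rests on an occupation estimate for $w+\psi$ that holds simultaneously for all absolutely continuous $\psi$ (Theorem \ref{Th_occ}). For adapted $\psi$, estimates in terms of the $L^d$-norm are classical \cite{K86}. Their proof uses It\^o's formula, which is not available here.

Several ideas are borrowed. The parabolic system for the moments of the derivative is that of \cite{BFGM}; we add a killing term, which removes all integrability assumptions on the drift. The freezing of a perturbation on short intervals goes back to \cite{Davie,CG,ALL}, and the comparison of a solution with a flow to \cite{Sh}. In Theorem \ref{Th_occ} we use that a rectifiable curve is nearly straight at most scales, as in \cite{Jones}, and that the scarcity of straight runs can be iterated over scales, as in \cite{AB}.

Section \ref{Sec_prelim} contains estimates for smooth drifts and for averages along the Wiener path. The results are stated in Section \ref{Sec_main}. Approximating equations are introduced in Section \ref{Sec_approx}. Theorems \ref{Th_energy}, \ref{Th_occ} and \ref{Th_Ld} are proved in Sections \ref{Sec_energy}, \ref{Sec_occ} and \ref{Sec_Ld}, respectively. One counting lemma is left to the Appendix.

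\section{Preliminaries: derivatives and averages}\label{Sec_prelim}
We write $B_R$ for the closed ball of radius $R$ about the origin, and $\Var_I\psi$ for the total variation of $\psi$ on $I$. The index is omitted when $I=[0,1]$. Let $\cP_\Lambda$ be the set of absolutely continuous $\psi:[0,1]\to B_\Lambda$ with $\Var\psi\leq\Lambda$. A path given on a subinterval is extended by constants. \emph{Smooth} means infinitely differentiable with compact support. Unless stated otherwise, constants $C$ depend only on $d$.

\begin{Definition}
A statement depending on $\Lambda\geq1$ holds \emph{with high probability} (w.h.p.) in $\Lambda$ if for every $A$ it holds outside an event of probability at most $C_A\Lambda^{-A}$. Here $C_A$ may depend on $A$, $d$ and fixed exponents, but not on the functions involved.
\end{Definition}
An example is the event $\Omega_\Lambda=\{\sup_t|w_t|\leq\Lambda\}$. By the Borel--Cantelli lemma, a statement that holds w.h.p. in $2^k$ holds almost surely for all large $k$.

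\begin{Proposition}[Morrey's inequality, see \cite{GT}, Ch.~7]\label{Prop_Morrey}
Let $u$ be Lipschitz on a ball $D$, and let $m\geq2d$, $\tau>0$. Then for $x,y\in D$,
$$
|u(x)-u(y)|\leq C|x-y|^{1-d/m}\|\nabla u\|_{L^m(D)}\leq C\tau^{-d/m}(|x-y|+\tau)\|\nabla u\|_{L^m(D)},
$$
where $C$ does not depend on $m$ or $D$.
\end{Proposition}

Let $b$ be a smooth drift and $g$ a smooth real function on $[0,1]\times\R$. Denote by $\vp_{s,t}$ the flow of \eqref{eq_main} with drift $b$, and put
$$
G_{s,t}(x)=\int_s^tg(r,\vp_{s,r}(x))\,dr,\qquad \Phi_{s,t}=(\vp_{s,t},G_{s,t}),\qquad F=(b,g).
$$

\begin{Lemma}\label{Lem_der}
Let $m$ be even, and let $\kappa,\lambda\geq0$ be such that for all $r$ and all $\zeta\in H^1(\R)$,
\begin{equation}\label{eq_form}
(9dm^2-\kappa)\int|F(r,x)|^2\zeta^2dx\leq\frac14\int|\nabla\zeta|^2dx+\lambda\int\zeta^2dx.
\end{equation}
Then for $s\leq t$ and any balls $D,D'$,
$$
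\E\int_D|\nabla\Phi_{s,t}(x)|^m e^{-\kappa\int_s^t|F(r,\vp_{s,r}(x))|^2dr}\1_{D'}(\vp_{s,t}(x))\,dx\leq(d+1)^{m/2}e^{\lambda(t-s)}\sqrt{|D||D'|}.
$$
\end{Lemma}
Note that \eqref{eq_form} is automatic for $\kappa=9dm^2$, $\lambda=0$.
\begin{proof}
Let $A$ be the square matrix with columns $\partial_1F,\dots,\partial_dF,0$. Let $Y_{s,t}(x)$ solve $\partial_tY=A(t,\vp_{s,t}(x))Y$ with $Y_{s,s}$ the identity. Its first $d$ columns form $\nabla\Phi_{s,t}(x)$. Put $\xi=(\sum_{i=1}^{d+1}e_i\otimes e_i)^{\otimes m/2}$. Then $|\xi|^2=(d+1)^{m/2}$ and $\xi\cdot(Y^\top)^{\otimes m}\xi=|Y|^m$, where $|Y|$ is the Hilbert--Schmidt norm.

For a smooth $\chi\geq\1_{D'}$ set
$$
u(s,x)=\E\Big[\chi(\vp_{s,t}(x))\,e^{-\kappa\int_s^t|F(r,\vp_{s,r}(x))|^2dr}\,(Y_{s,t}(x)^\top)^{\otimes m}\xi\Big].
$$
This function and its derivatives decay rapidly in $x$. By the Feynman--Kac formula,
$$
\partial_su+\tfrac12\Delta u+b\cdot\nabla u+\mathcal Au-\kappa|F|^2u=0,\qquad u(t,\cdot)=\chi\xi,
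$$
where $\mathcal A$ is the sum of the $m$ operators that apply $A^\top$ to one tensor factor. Since $A^\top=\sum_{i\leq d}\partial_i(e_iF^\top)$, we have $\mathcal A=\sum_i\partial_i\mathcal B_i$ with $\|\mathcal B_i\|\leq m|F|$. Integration by parts gives
$$
\Big|\int u\cdot(b\cdot\nabla u+\mathcal Au)\Big|\leq3m\sqrt d\int|F||u||\nabla u|\leq\frac14\int|\nabla u|^2+9dm^2\int|F|^2|u|^2.
$$
With \eqref{eq_form} this yields $-\frac12\frac{d}{ds}\|u\|_2^2\leq\lambda\|u\|_2^2$. Hence
$$
\int_D\xi\cdot u(s,x)\,dx\leq|D|^{1/2}|\xi|^2e^{\lambda(t-s)}\|\chi\|_2 .
$$
It remains to let $\chi$ decrease to $\1_{D'}$.
\end{proof}

For a smooth $g$ and $I=[s,t]$ define the average
$$
T_I(x)=T_{s,t}(x)=\int_s^tg(r,w_r+x)\,dr .
$$

\begin{Lemma}\label{Lem_av}
Let $\Lambda$ be a power of $2$.
\begin{enumerate}[1)]
\item Suppose $|g|\leq1$. Then w.h.p. in $\Lambda$, for all dyadic $I=[s,t]$, all $x,y\in B_\Lambda$ and all absolutely continuous $\psi:I\to B_\Lambda$,
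\begin{align}
|T_I(x)-T_I(y)|&\leq\Lambda|I|^{1/4}(|x-y|+|I|),\label{eq_T}\\
\Big|\int_Ig(r,w_r+\psi_r)\,dr-T_I(\psi_s)\Big|&\leq\Lambda|I|^{1/4}(\Var_I\psi+|I|).\label{eq_freeze}
\end{align}
\item Suppose that $g=g(x)$, $|g|\leq\Lambda$, and
\begin{equation}\label{eq_delta}
\int g^2\zeta^2\leq\delta^2\int|\nabla\zeta|^2,\qquad\zeta\in H^1(\R).
\end{equation}
Let $\beta>0$, $h=\Lambda^{-12}$, $t_i=ih$. Then w.h.p. in $\Lambda$, for all $u<v$, all $x,y\in B_\Lambda$ and all absolutely continuous $\psi:[0,1]\to B_\Lambda$, with $x_i=\psi_{t_i}$,
\begin{align}
|T_{t_u,t_v}(x)-T_{t_u,t_v}(y)|&\leq\delta\Lambda^\beta(|x-y|+h/\Lambda),\label{eq_Lip}\\
\Big|\sum_{i=u}^{v-1}T_{t_i,t_{i+1}}(x_i)-T_{t_u,t_v}(x_u)\Big|&\leq\delta\Lambda^\beta\sum_{i=u}^{v-2}(|x_{i+1}-x_i|+h/\Lambda),\label{eq_run}\\
\Big|\int_0^1g(w_r+\psi_r)\,dr-\sum_iT_{t_i,t_{i+1}}(x_i)\Big|&\leq\Lambda^{-1}(\Var\psi+1).\label{eq_disc}
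\end{align}
\end{enumerate}
\end{Lemma}
\begin{proof}
Suppose that $\int g(r,\cdot)^2\zeta^2\leq\delta^2\big(\int|\nabla\zeta|^2+|I|^{-1}\int\zeta^2\big)$. Apply Lemma \ref{Lem_der} with $b=0$, $\kappa=0$ and the function $g/(6\sqrt d\,m\delta)$. Since $T_I(x)=G_{s,t}(x+w_s)$, we get
\begin{equation}\label{eq_mom}
\E\,\1_{\Omega_\Lambda}\int_{B_\Lambda}|\nabla T_I|^m\leq C_m\delta^m\Lambda^d .
\end{equation}

In case 1) this holds with $\delta=|I|^{1/2}$. Take $m\geq16d$ and sum over the dyadic intervals. We find that $\|\nabla T_I\|_{L^m(B_\Lambda)}\leq\Lambda^{1/2}|I|^{3/8}$ for all of them, outside an event of probability $\P(\Omega_\Lambda^c)+C_m\Lambda^{d-m/2}$. Proposition \ref{Prop_Morrey} with $\tau=|I|$ gives \eqref{eq_T} with $C\Lambda^{1/2}$ in place of $\Lambda$.

Now split $I$ into $2^n$ equal intervals $I'=[s',t']$ and put $S_n=\sum_{I'}T_{I'}(\psi_{s'})$. Then $S_0=T_I(\psi_s)$, the sums $S_n$ converge to the integral in \eqref{eq_freeze}, and
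$$
|S_{n+1}-S_n|\leq C\Lambda^{1/2}(2^{-n}|I|)^{1/4}(\Var_I\psi+|I|).
$$
As $m$ is arbitrary, 1) follows.

In case 2), inequality \eqref{eq_Lip} follows from \eqref{eq_mom} with large $m$, Chebyshev's inequality, a union bound over $u,v$, and Proposition \ref{Prop_Morrey} with $\tau=h/\Lambda$. The difference in \eqref{eq_run} equals $\sum_{i=u}^{v-2}\big(T_{t_{i+1},t_v}(x_{i+1})-T_{t_{i+1},t_v}(x_i)\big)$, so \eqref{eq_Lip} applies. Finally, \eqref{eq_disc} is \eqref{eq_freeze} for $g/\Lambda$, summed over the grid.
\end{proof}

The next lemma lets us replace Borel functions by smooth ones along all paths at once.

\begin{Lemma}\label{Lem_small}
For every $\Lambda=2^n$ and $\veps>0$ there is $\veps'>0$ with the following property. If $g$ is Borel, $0\leq g\leq1$ and $\|g\|_{L^1([0,1]\times\R)}\leq\veps'$, then w.h.p. in $\Lambda$,
$$
\sup_{\psi\in\cP_\Lambda}\int_0^1g(r,w_r+\psi_r)\,dr\leq\veps .
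$$
\end{Lemma}
\begin{proof}
First let $g$ be smooth. Use Lemma \ref{Lem_av} with $2\Lambda$. For a dyadic $I$ of length $h$, compare $T_I(x)$ with its mean over the ball of radius $h$ about $x$. By \eqref{eq_T}, $T_I(x)\leq Ch^{-d}\int_I\int g+4\Lambda h^{5/4}$. By \eqref{eq_freeze} the supremum is at most $Ch^{-d}\|g\|_{L^1}+C\Lambda^2h^{1/4}$. Choose $h$ first and then $\veps'$.

The indicator of an open set is an increasing limit of non-negative smooth functions, and the corresponding exceptional events increase. So the assertion holds for such indicators. A general $g$ is at most $\sqrt{\veps'}+\1_U$, with $U$ open of measure at most $2\sqrt{\veps'}$.
\end{proof}

\begin{Remark}\label{Rem_cont}
Let $g$ be bounded and Borel. Almost surely, the map $\psi\mapsto\int_0^\cdot g(r,w_r+\psi_r)dr$ is continuous on every $\cP_\Lambda$ in the uniform metric. Indeed, apply Lemma \ref{Lem_small} with $\Lambda=2^n$, $\veps=2^{-n}$ to the difference between $g\1_{B_{2\Lambda}}$ and its mollification. This shows that the map is a uniform limit of continuous maps.
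\end{Remark}

\section{The main results}\label{Sec_main}
\begin{Definition}
Fix a trajectory of $w$ and a closed interval $J\subset[0,1]$. A \emph{solution} on $J$ is a continuous function $X:J\to\R$ such that $\int_J|a(r,X_r)|dr<\infty$ and \eqref{eq_main} holds for all $s,t\in J$. Its \emph{energy} is
$$
\cE(X)=\int_J|a(r,X_r)|^2dr .
$$
\end{Definition}
No measurability with respect to $w$ is required. In the theorems below the exceptional null set depends on the drift, but not on the interval, the initial data or the solution.

\begin{Theorem}\label{Th_energy}
Let $d\geq1$ and let $a:[0,1]\times\R\to\R$ be any Borel mapping. With probability one the following is true.
\begin{enumerate}[1)]
\item If two solutions of finite energy on the same interval are equal at some moment, then they coincide.
\item For all $R,E>0$ there is $\rho_0>0$ with the following property. If $X,Y$ are solutions on $J$ with values in $B_R$ and $\cE(X)+\cE(Y)\leq E$, and if $|X_s-Y_s|\leq\rho_0$ for some $s\in J$, then
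$$
\max_{t\in J}|X_t-Y_t|\leq|X_s-Y_s|^\alpha,\qquad\alpha=\tfrac12e^{-CE},
$$
where $C$ depends only on $d$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{Th_Ld}
Let $d\geq3$ and let $a$ be Borel with $|a(t,x)|\leq f(x)$ for all $t,x$, where $f\in L^d(\R)+L^\infty(\R)$ is a finite Borel function. With probability one the following is true.
\begin{enumerate}[1)]
\item For every $s\in[0,1]$ and $x\in\R$ there is exactly one solution $t\mapsto\vp_{s,t}(x)$ on $[0,1]$ that equals $x$ at time $s$. Every solution on a subinterval is a restriction of one of these.
\item The map $(s,t,x)\mapsto\vp_{s,t}(x)$ is continuous, and $\vp_{t,u}\circ\vp_{s,t}=\vp_{s,u}$ for all $s,t,u$. Each $\vp_{s,t}$ is a homeomorphism of $\R$, locally H\"older continuous with any exponent less than $1$, uniformly in $s,t$.
\end{enumerate}
Moreover, for fixed $s,t$, almost surely $\vp_{s,t}\in W^{1,m}_{loc}(\R,\R)$ for all $m<\infty$. In particular, $\vp_{s,t}$ is differentiable almost everywhere.
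\end{Theorem}

The new part of Theorem \ref{Th_Ld} is statement 1). Sobolev regularity of the flow of adapted solutions was obtained in \cite{RZ,LZ}. Statement 1) does not follow from Theorem \ref{Th_energy}. For example, if $|a(x)|=|x|^{-1}|\log|x||^{-1/2}$ near the origin and $a$ vanishes away from it, then $a\in L^d$, but $\int_0^1|a(w_r)|^2dr=\infty$.

What replaces the energy is the following estimate. Put
$$
\gamma=10^{-4}/d,\qquad V_k(\psi)=\int_0^1|\dot\psi_r|\min\{1,(2^{-k}|\dot\psi_r|)^\gamma\}\,dr .
$$
Thus $V_k(\psi)\leq\Var\psi$, and the slow part of the motion is discounted.

\begin{Theorem}\label{Th_occ}
Let $d\geq3$ and let $f\in L^d(\R)$ be a non-negative finite Borel function. With probability one, for every $\veps>0$ there is $k_0$ such that
$$
\int_0^1(f\1_{f>2^k})(w_r+\psi_r)\,dr\leq\veps V_k(\psi)+2^{-\gamma k}
$$
for all $k\geq k_0$ and all absolutely continuous $\psi:[0,1]\to B_{4^k}$.
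\end{Theorem}

\begin{Remark}
Theorem \ref{Th_energy} does not assert existence, which may fail for a general Borel drift. If $a$ is bounded, then every solution has finite energy, and we recover Davie's uniqueness theorem.
\end{Remark}

\begin{Example}
The exponent $2$ in the energy cannot be lowered. Let $d=1$ and $a(t,x)=t^{-\beta}\operatorname{sign}x$ with $1/2<\beta<1$ (compare \cite{GG}, Remark 1.11). By the law of the iterated logarithm, both functions $w_t\pm t^{1-\beta}/(1-\beta)$ are solutions for small $t$. Along them the drift belongs to $L^q$ for all $q<1/\beta$.
\end{Example}

\begin{Remark}
On the event of Theorem \ref{Th_energy}, the continuity equation
$$
\partial_t\mu_t+\operatorname{div}\big(a(t,\cdot+w_t)\mu_t\big)=0
$$
has, for every $\mu_0$, at most one weakly continuous probability solution such that $\int_0^1\int|a(t,x+w_t)|^2\mu_t(dx)dt<\infty$. Indeed, by the superposition principle (\cite{AGS}, Theorem 8.2.1), the $\mu_t$ are the marginals of a measure carried by integral curves of finite energy. Each such curve is determined by its starting point.
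\end{Remark}

\begin{Remark}
The majorant $f(x)$ in Theorem \ref{Th_Ld} cannot be replaced by the condition $a\in L^\infty_tL^d_x$. In that class there is an equation with a weak solution but no strong one \cite{LZ}, and this excludes path-by-path uniqueness. Our proof of Theorem \ref{Th_Ld} does not cover $d=2$, nor drifts that are only small in weak $L^d$.
\end{Remark}

Both uniqueness theorems are proved by comparing a solution with the flow of a smooth drift bounded by $M$. In Theorem \ref{Th_Ld} this flow expands distances by at most a small power of $M$, while Theorem \ref{Th_occ} makes the truncation error polynomially small. In Theorem \ref{Th_energy} the smooth flow is controlled only where its own energy is small. We therefore carry the energy along as an additional coordinate.

\section{Approximation by equations with smooth coefficients}\label{Sec_approx}
Fix an integer $R$. Solutions with values in $B_R$ are not affected if $a$ is replaced by $a\1_{B_R}$, and we make this replacement here and in Section \ref{Sec_energy}. Put
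$$
M=2^k,\qquad h=M^{-24},\qquad\tau=M^{-26},\qquad t_i=ih .
$$
By Lemma \ref{Lem_small} there is a mollification $a_k$ of $a\1_{|a|\leq M}$ such that, almost surely for large $k$,
\begin{equation}\label{eq_ak}
\sup_{\psi\in\cP_{M^2}}\int_0^1\big|a_k-a\1_{|a|\leq M}\big|(r,w_r+\psi_r)\,dr\leq M^{-2}.
\end{equation}
Let $\vp^k,G^k,\Phi^k$ be the objects of Section \ref{Sec_prelim} for $b=a_k$ and $g=g_k:=|a_k|^2/M$. Both $|a_k|$ and $g_k$ are at most $M$.

For a solution $X$ on $J$ and $[t_i,t_{i+1}]\subset J$ put
$$
z_i=\vp^k_{t_i,t_{i+1}}(X_{t_i}),\qquad\veps_i=|z_i-X_{t_{i+1}}|,\qquad U_k(X)=\int_J(|a|\1_{|a|>M})(r,X_r)\,dr .
$$

\begin{Lemma}\label{Lem_step}
Almost surely, for all large $k$, every solution $X$ with values in $B_R$ and $\int_J|a(r,X_r)|dr\leq M$ satisfies $z_i\in B_{R+1}$ and
$$
\sum_i(\veps_i+\tau)\leq U_k(X)+CM^{-2},\qquad\sum_iG^k_{t_i,t_{i+1}}(X_{t_i})\leq\frac{\cE(X)}{M}+CM^{-2}.
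$$
\end{Lemma}
\begin{proof}
The first assertion follows from the uniform continuity of $w$. For large $k$ we have $X-w\in\cP_{M^2}$. On $I=[t_i,t_{i+1}]$ put $Z_r=\vp^k_{t_i,r}(X_{t_i})$. The functions $X-w$ and $Z-w$ start from the same point, and $\Var_I(Z-w)\leq Mh$.

Apply \eqref{eq_freeze} with $\Lambda=M^2$ to both functions, taking for $g$ the components of $F/M$, where $F=(a_k,g_k)$. This gives
$$
\Big|\int_I\big(F(r,X_r)-F(r,Z_r)\big)dr\Big|\leq CM^{-3}\big(\Var_I(X-w)+Mh\big).
$$
The sum of the right-hand sides over $i$ is at most $CM^{-2}$. It remains to note that \eqref{eq_ak} implies
$$
\int_J|a-a_k|(r,X_r)\,dr\leq U_k(X)+M^{-2},\qquad\int_Jg_k(r,X_r)\,dr\leq\frac{\cE(X)}M+2M^{-2}.\qedhere
$$
\end{proof}

For grid points $s<t$ in $J$, the flow property gives the telescoping identity
\begin{equation}\label{eq_tel}
\vp^k_{s,t}(X_s)-X_t=\sum_{s\leq t_i<t}\big(\vp^k_{t_{i+1},t}(z_i)-\vp^k_{t_{i+1},t}(X_{t_{i+1}})\big).
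\end{equation}

\section{The proof of Theorem \ref{Th_energy}}\label{Sec_energy}
Put $\theta=\theta_k=1/(k2^k)$. Note that $M^{-2}$, $\sqrt h$ and $\tau$ are all $o(\theta)$.

\begin{Lemma}\label{Lem_loc}
There is $C_1=C_1(d)\geq1$ such that, almost surely for large $k$, the following holds for all grid points $s\leq t$. If $x\in B_R$, $G^k_{s,t}(x)\leq\theta/2$ and $|x-y|\leq\theta/(4C_1)$, then
$$
|\Phi^k_{s,t}(x)-\Phi^k_{s,t}(y)|\leq C_1(|x-y|+\tau).
$$
\end{Lemma}
\begin{proof}
Use Lemma \ref{Lem_der} with $m=2dk$, $\kappa=9dm^2$, $\lambda=0$, $D=B_{R+1}$ and $D'=B_{M^2}$. Here $|F|^2\leq2|a_k|^2=2Mg_k$. So on the set $\{G^k_{s,t}<\theta\}$ the exponential factor is at least $e^{-2\kappa/k}=e^{-36d^2m}$. On $\Omega_M$ the flow maps $D$ into $D'$ when $k$ is large. Hence
$$
\E\,\1_{\Omega_M}\int_D|\nabla\Phi^k_{s,t}|^m\1_{G^k_{s,t}<\theta}\,dx\leq C^mM^{2d}.
$$
There are $O(M^{48})$ pairs $(s,t)$, and $M\leq2^m$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely for large $k$ and all $s,t$,
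$$
\big\|\nabla\Phi^k_{s,t}\,\1_{G^k_{s,t}<\theta}\big\|_{L^m(D)}\leq C .
$$

Note that $\tau^{-d/m}=2^{13}$. Proposition \ref{Prop_Morrey}, applied on $D$ to $\min\{G^k_{s,t},\theta\}$, shows that this function changes by at most $C_1(|x-y|+\tau)$ between $x$ and $y$. Therefore $G^k_{s,t}<\theta$ on the whole ball of radius $\theta/(4C_1)$ about $x$. On that ball apply Proposition \ref{Prop_Morrey} to $\Phi^k_{s,t}$ itself.
\end{proof}

Put $c=1/(16C_1)$.

\begin{Lemma}\label{Lem_double}
Almost surely there is $k_0$ such that the following holds for $k\geq k_0$ and any solutions $X,Y$ on any interval $[s,t]$ with values in $B_R$. If $\cE(X)+\cE(Y)\leq c/k$ and $|X_s-Y_s|\leq c\theta_k$, then $|X_t-Y_t|<\theta_k$.
\end{Lemma}
\begin{proof}
On a time interval of length $h$ the difference $X-Y$ changes by at most $2\sqrt h$. So it suffices to show, for grid points $s,t$, that $|X_s-Y_s|\leq2c\theta$ implies $|X_t-Y_t|\leq\theta/2$.

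We have $U_k(X)\leq\cE(X)/M\leq c\theta$. By Lemma \ref{Lem_step},
$$
\sum_i(\veps_i+\tau)\leq2c\theta,\qquad\sum_iG^k_{t_i,t_{i+1}}(X_{t_i})\leq2c\theta .
$$
We claim that $q_i:=G^k_{t_i,t}(X_{t_i})\leq\theta/4$ for all $i$. This is clear when $t_i=t$. Suppose that it holds for all indices greater than $i$. Then Lemma \ref{Lem_loc} applies to the points $X_{t_{i+1}}$ and $z_i$, and
$$
q_i=G^k_{t_i,t_{i+1}}(X_{t_i})+G^k_{t_{i+1},t}(z_i)\leq G^k_{t_i,t_{i+1}}(X_{t_i})+q_{i+1}+C_1(\veps_i+\tau).
$$
Adding this inequality to those for the later indices, we get $q_i\leq2c\theta+2cC_1\theta\leq\theta/4$. The claim follows.

Now Lemma \ref{Lem_loc} applies to every term of \eqref{eq_tel}, and $|\vp^k_{s,t}(X_s)-X_t|\leq\theta/8$. The same is true for $Y$. One more application gives
$$
|\vp^k_{s,t}(X_s)-\vp^k_{s,t}(Y_s)|\leq C_1(2c\theta+\tau)\leq\theta/4 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_energy}]
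Choose an integer $\ell$ with $2^{-\ell}\leq c$, so that $\theta_{k+\ell}\leq c\theta_k$. By Lemma \ref{Lem_double}, for $k\geq k_0$ the distance $|X-Y|$ can pass from $\theta_{k+\ell}$ to $\theta_k$ only if the two solutions spend energy greater than $c/k$ during the passage.

Let $s<t$ and $k_0\leq k_2<k_1-\ell$. Suppose that $|X_s-Y_s|\leq\theta_{k_1}$ and $|X_t-Y_t|\geq\theta_{k_2}$. The successive hitting times of the levels $\theta_{k_2+i\ell}$ give
$$
E\geq\sum_{i\geq0:\ k_2+(i+1)\ell\leq k_1}\frac{c}{k_2+i\ell}\geq\frac c\ell\log\frac{k_1-\ell}{k_2}.
$$
Put $C=\ell/c$, and let $k_2$ be the largest integer less than $(k_1-\ell)e^{-CE}$. Then the last inequality is impossible. So for large $k_1$, the bound $|X_s-Y_s|\leq\theta_{k_1}$ implies
$$
|X_t-Y_t|<\theta_{k_2}\leq\theta_{k_1+1}^{\,\alpha}.
$$
Take $k_1$ as large as possible, or let $k_1\to\infty$ if $X_s=Y_s$. This proves the estimate in 2) for $t\geq s$.

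The function $X_{1-r}$ solves \eqref{eq_main} with the drift $-a(1-r,x)$ and the Wiener process $w_{1-r}-w_1$. This gives the case $t\leq s$. Intersecting over integer $R$, we obtain 2), and 1) is a special case of it.
\end{proof}

\section{The proof of Theorem \ref{Th_occ}}\label{Sec_occ}
The level sets of $f$ are treated one at a time. Each level can be bounded by a small multiple of $\Var\psi$, but these multiples are not summable. We show that only the \emph{bending} of $\psi$ near the scale of the level has to be paid for. The bending, summed over all scales, is bounded by the length.

\begin{Lemma}\label{Lem_fb}
Let $\rho$ be a power of $2$ and $\sigma\in(0,1]$. Let $S\subset\R$ satisfy $|S|\leq\rho^d$ and $|S\cap Q|\leq\sigma|Q|$ for every dyadic cube $Q$ of side $\rho$. Then every mollification $g$ of $\rho^{-1}\1_S$ satisfies \eqref{eq_delta} with $\delta=C\sigma^{1/(3d)}$.
\end{Lemma}
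\begin{proof}
Put $\ell=\sigma^{-2/(3d)}$. The part $S'$ of $S$ within distance $\ell\rho$ of $x$ has measure at most $C\sigma(\ell\rho)^d$, and $\int_{S'}|x-y|^{2-d}dy\leq C|S'|^{2/d}$. Hence
$$
\rho^{-2}\int_S|x-y|^{2-d}dy\leq C\big(\ell^2\sigma^{2/d}+\ell^{2-d}\big)\leq C\sigma^{2/(3d)}.
$$
By Schur's test, $\int W\zeta^2\leq\|(-\Delta)^{-1}W\|_\infty\int|\nabla\zeta|^2$ for $W\geq0$. This gives \eqref{eq_delta} for $\rho^{-1}\1_S$. By Jensen's inequality it is preserved under mollification.
\end{proof}

For a large integer $n$, let $K$ be the largest power of $2$ not exceeding $n^{1/(24d)}$, and put
$$
p=2400d,\qquad L=K^p,\qquad\Lambda=L^4,\qquad h=\Lambda^{-12},\qquad t_i=ih .
$$
Then $n^{99}\leq L\leq n^{100}$. Define the \emph{excess} of a path on $[0,1]$ by
$$
\exc\psi=\sum_i|\psi_{t_{i+1}}-\psi_{t_i}|-|\psi_1-\psi_0|\geq0 .
$$

\begin{Lemma}\label{Lem_block}
Let $g$ be a smooth function on $\R$ with $0\leq g\leq L$, supported in $n$ balls of radius $d/L$ and satisfying \eqref{eq_delta} with $\delta=Cn^{-1/(3d)}$. Then w.h.p. in $n$, for all absolutely continuous $\psi:[0,1]\to\R$,
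\begin{equation}\label{eq_block}
\int_0^1g(w_r+\psi_r)\,dr\leq n^{-1/(6d)}\exc\psi+L^{-2}\Var\psi+2nL^{-1/2}.
\end{equation}
\end{Lemma}
\begin{proof}
\emph{Two properties of $w$.} Put $r_i=K^{-i}$. For $0\leq i\leq p$, split $[0,1]$ into intervals of length $r_i^2$, called the intervals of generation $i$. Each of them has $K^2$ children. We claim that w.h.p.:
\begin{enumerate}[(i)]
\item on every interval of generation $i$ the oscillation of $w$ is at most $r_iK^{1/20}$;
\item for every interval of generation $i<p$ and every straight line $\Gamma$, at most $K^{1/2}$ children have a left endpoint $t$ with $\operatorname{dist}(w_t,\Gamma)\leq r_{i+1}K^{1/10}$.
\end{enumerate}
Property (i) is a Gaussian tail bound. For (ii), rescale so that the left endpoints are $0,1,\dots,K^2-1$, and first fix $\Gamma$. Since $d-1\geq2$, from any starting point $w_t$ is within $2K^{1/10}$ of $\Gamma$ with probability at most $CK^{1/5}/t$. So the expected number of such integer times is at most $CK^{1/5}\log K$. By Chebyshev's inequality and the strong Markov property, this number exceeds $K^{1/2}$ with probability at most $2^{-K^{1/4}}$. By (i) the rescaled path stays within $K^2$ of its starting point. Within distance $2K^2$ of that point, every line is within distance $1$ of one of $K^C$ fixed lines. A union bound proves (ii).

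\emph{Straightening of $\psi$.} If $\Var\psi\geq L^3$, or if $w+\psi$ misses the support of $g$, then \eqref{eq_block} is trivial. Otherwise $\psi$ stays within distance $\Lambda$ of the centre of one of the $n$ balls. Apply Lemma \ref{Lem_av} to the $n$ corresponding translates of $g$, with $\beta=1/(9600d)$. We may then use \eqref{eq_run} and \eqref{eq_disc}, and for large $n$ we have $4K^2\delta\Lambda^\beta\leq n^{-1/(6d)}$.

Let $e$ be a unit vector with $e\cdot(\psi_1-\psi_0)=|\psi_1-\psi_0|$, and let $\perp$ denote the projection onto its orthogonal complement. Put
$$
x_i=\psi_{t_i},\qquad\Delta_i=x_{i+1}-x_i,\qquad D_i=|\Delta_i|-e\cdot\Delta_i\geq0 .
$$
Then $\sum_iD_i=\exc\psi$. Since $|\Delta_i^\perp|^2\leq2|\Delta_i|D_i$, we have $|\Delta_i^\perp|\leq|\Delta_i|/(2K)+KD_i$. Therefore
\begin{equation}\label{eq_sigma}
\sigma_i:=\frac{e\cdot\Delta_i}K-|\Delta_i^\perp|\geq\frac{|\Delta_i|}{2K}-2KD_i .
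\end{equation}

Call $u\in\{0,\dots,h^{-1}-1\}$ a \emph{record} if $\sum_{i<u}\sigma_i\geq\sum_{i<u'}\sigma_i$ for all $u'<u$. For a record $u$, let $v$ be the next record, or $v=h^{-1}$ if there is none. Then $\sum_{i=u}^{v-2}\sigma_i\leq0$, and \eqref{eq_sigma} gives
$$
\sum_{i=u}^{v-2}|\Delta_i|\leq4K^2\sum_{i=u}^{v-2}D_i .
$$
Define the step function $\tilde\psi$ to be $x_u$ on $[t_u,t_v)$. By \eqref{eq_disc} and \eqref{eq_run},
\begin{equation}\label{eq_tilde}
\int_0^1g(w_r+\psi_r)\,dr\leq\int_0^1g(w_r+\tilde\psi_r)\,dr+n^{-1/(6d)}\exc\psi+\Lambda^{-1}(\Var\psi+2).
\end{equation}
The sum of the $\sigma_i$ between two records is non-negative. Hence $\tilde\psi$ moves in a narrow cone:
\begin{equation}\label{eq_cone}
|(\tilde\psi_t-\tilde\psi_s)^\perp|\leq K^{-1}|\tilde\psi_t-\tilde\psi_s|\qquad\text{for all }s,t .
\end{equation}

\emph{The straightened path rarely visits the support.} Fix one of the $n$ balls. Its radius is $dr_p$; let $y$ be its centre. Say that an interval is \emph{hit} if $w+\tilde\psi$ visits this ball during it.

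Let an interval of generation $i<p$ contain two visiting times $s$ and $t$. By (i), $|\tilde\psi_t-\tilde\psi_s|\leq2r_iK^{1/20}$. By \eqref{eq_cone}, the component of this increment orthogonal to $e$ is at most $2r_{i+1}K^{1/20}$. So $w_t$ is within $dr_p+2r_{i+1}K^{1/20}$ of the line $\Gamma=y-\tilde\psi_s+\mathbb Re$. By (i) again, at the left endpoint of the child containing $t$ the path $w$ is within $r_{i+1}K^{1/10}$ of $\Gamma$.

Keeping $s$ fixed, we conclude from (ii) that a hit interval has at most $K^{1/2}$ hit children. Thus at most $L^{1/2}$ intervals of generation $p$ are hit, each of length $L^{-2}$. As $g\leq L$, the integral on the right of \eqref{eq_tilde} is at most $nL^{-1/2}$.
\end{proof}

A path $\psi$ that knows the future may seek out the time intervals on which \eqref{eq_block} fails. The next lemma, proved in the Appendix, shows that this is expensive.

\begin{Lemma}\label{Lem_count}
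There is $C_0=C_0(d)$ with the following property. Let $w$ be a Wiener process on $[0,N]$, $N\geq2$ an integer, and let $H$ be a union of $n$ balls of radius at most $1$. For $0\leq u<N$, let $A_u$ be an event determined by the increments of $w$ on $[u,u+1]$, with $\P(A_u)\leq q\leq1$. Let $\mu\in(0,1]$ and an integer $\ell\geq1$ satisfy
$$
C_0\,n\,q^{1/2}\mu^{-d}\ell^{-1/14}\leq1 .
$$
Then, outside an event of probability $Cn/N$, the following holds for all absolutely continuous $\psi$. The number of $u$ such that $A_u$ occurs and $w+\psi$ visits $H$ during $[u,u+1]$ is at most
$$
\ell\big(\mu\Psi+2\log N\big),\qquad\Psi=\int_0^N|\dot\psi_r|\min\{1,|\dot\psi_r|^\gamma\}\,dr .
$$
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{Th_occ}]
Only large values of $f$ matter, so we may assume that $\|f\|_d\leq1$. We write $V_k$ for $V_k(\psi)$.

\emph{Decomposition of $f$.} Let $S_j=\{2^j<f\leq2^{j+1}\}$. For a dyadic cube $Q$ of side $2^{-j}$ put $\sigma_Q=|S_j\cap Q|/|Q|$. Then
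\begin{equation}\label{eq_sum}
\sum_j\sum_Q\sigma_Q=\sum_j2^{jd}|S_j|\leq1 .
\end{equation}
Let $S_j^*$ be the part of $S_j$ lying in cubes with $\sigma_Q\leq2^{-j/1000}$. For $n=2,4,8,\dots$, let $S_{j,n}$ be the part lying in cubes with $1/n<\sigma_Q\leq2/n$. Then $S_j$ is covered by $S_j^*$ and the sets $S_{j,n}$ with $n\leq2^{1+j/1000}$.

By \eqref{eq_sum}, for a given $n$ there are fewer than $n$ such cubes in all levels together. In particular, $S_{j,n}$ is non-empty for fewer than $n$ values of $j$. So the smallest $n$ that occurs at some level $j\geq k$, denoted by $n_0(k)$, tends to infinity with $k$.

Fix $j\geq k$. If $\Var\psi>4^j$, then level $j$ contributes at most $2^{j+1}\leq2^{1-j}\Var\psi$. Otherwise $\psi\in\cP_{4^j}$. Let $S$ be one of the at most $j+2$ covering sets, intersected with $B_{2\cdot4^j}$. By Lemma \ref{Lem_small} there is a mollification $g$ of $2^j\1_S$, of radius at most $2^{-j}$, such that almost surely for large $j$,
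$$
\sup_{\psi\in\cP_{4^j}}\int_0^1|g-2^j\1_S|(w_r+\psi_r)\,dr\leq2^{-j}.
$$
Since $f\leq2^{j+1}$ on $S_j$, it suffices to estimate the integrals of these functions $g$.

\emph{The set $S_j^*$.} By Lemma \ref{Lem_fb}, condition \eqref{eq_delta} holds with $\delta=C2^{-j/(3000d)}$. Apply Lemma \ref{Lem_av} with $\Lambda=4^{j+1}$ and $\beta=1/(12000d)$. Comparing $T_{0,1}(\psi_0)$ with its mean over a unit ball, we get from \eqref{eq_Lip}
$$
T_{0,1}(\psi_0)\leq C\int g+2\delta\Lambda^\beta,\qquad\text{where }\int g\leq2^{-j(d-1)}.
$$
With \eqref{eq_run} and \eqref{eq_disc} this gives, almost surely for large $j$,
\begin{equation}\label{eq_dust}
\int_0^1g(w_r+\psi_r)\,dr\leq C2^{-j/(6000d)}(1+\Var\psi).
\end{equation}

\emph{The sets $S_{j,n}$.} Let $L$ and $h$ correspond to $n$ as in Lemma \ref{Lem_block}, and put $\lambda=L2^{-j}$. Note that $L\leq C2^{j/10}$. Split $[0,1]$ into $N=\lambda^{-2}$ \emph{blocks} of length $\lambda^2$. Divide time by $\lambda^2$ and space by $\lambda$. Then $g$ becomes $\lambda g(\lambda\,\cdot)$, and \eqref{eq_delta} is invariant under this change. By Lemma \ref{Lem_fb}, the new function satisfies the assumptions of Lemma \ref{Lem_block}.

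Call a block \emph{bad} if the exceptional event of that lemma occurs for the increments of $w$ on it. For large $n$ this has probability at most $L^{-4d-1}$. In the original units, on a block $I$ that is not bad,
\begin{equation}\label{eq_good}
\int_Ig(w_r+\psi_r)\,dr\leq n^{-1/(6d)}\exc_I\psi+L^{-2}\Var_I\psi+2nL^{-1/2}\lambda ,
\end{equation}
where $\exc_I$ is computed on the grid of step $h\lambda^2$. On any block the integral is at most $L\lambda$.

Call a block \emph{active} if $w+\psi$ visits the support of $g$ during it. Let $N_1$ be the number of active blocks, and $N_2$ the number of those that are bad. In rescaled units,
$$
\Psi=\lambda^{-1}\int_0^1|\dot\psi_r|\min\{1,(\lambda|\dot\psi_r|)^\gamma\}\,dr\leq\lambda^{-1}L^\gamma V_k .
$$
Apply Lemma \ref{Lem_count} twice: with $A_u$ the sure event, $\mu=1$, $\ell=n^{15}$; and with $A_u$ the event that block $u$ is bad, $\mu=L^{-2}$, $\ell=1$. The probabilities $Cn/N$ are summable over the pairs $(j,n)$. So almost surely, for large $j$ and all $n$ and $\psi$,
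\begin{equation}\label{eq_N}
\lambda N_1\leq n^{15}(L^\gamma V_k+Cj\lambda),\qquad\lambda N_2\leq L^{\gamma-2}V_k+Cj\lambda .
\end{equation}

Next we remove the slow part of the motion. Put
$$
\psi'_t=\int_0^t\dot\psi_r\1_{|\dot\psi_r|>2^kL^{-2}}\,dr .
$$
This path depends on $k$ and $n$, but not on $j$, and $\Var\psi'\leq L^{2\gamma}V_k$. On a block, the variation of $\psi-\psi'$ is at most $2^kL^{-2}\lambda^2\leq\lambda/L$. So \eqref{eq_good} remains true if $\psi$ is replaced by $\psi'$ on the right and the factor $2$ by $3$.

Let $\Sigma(t)$ be the sum of the absolute increments of $\psi'$ over the dyadic intervals of length $t$. The sum of $\exc_I\psi'$ over all blocks equals $\Sigma(h\lambda^2)-\Sigma(\lambda^2)$. Summing over the active blocks and using \eqref{eq_N}, we obtain
\begin{align}
\int_0^1g(w_r+\psi_r)\,dr&\leq n^{-1/(6d)}\big(\Sigma(h\lambda^2)-\Sigma(\lambda^2)\big)+L^{2\gamma-2}V_k+3nL^{-1/2}\lambda N_1+L\lambda N_2\notag\\
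&\leq n^{-1/(6d)}\big(\Sigma(hL^24^{-j})-\Sigma(L^24^{-j})\big)+n^{-2}V_k+2^{-j/2}.\label{eq_heavy}
\end{align}
In the last step we used $L\geq n^{99}$ and $L^2\leq C2^{j/5}$.

\emph{Summation.} As $t$ decreases, $\Sigma(t)$ increases, and it is bounded by $\Var\psi'$. For fixed $n$, the differences in \eqref{eq_heavy} therefore telescope, each dyadic scale being counted at most $\log_2(1/h)\leq C\log n$ times. Their sum over $j$ is at most $CL^{2\gamma}V_k\log n$, and $L^{2\gamma}\leq n^{1/(50d)}$. The term $n^{-2}V_k$ occurs fewer than $n$ times. Collecting these bounds and \eqref{eq_dust}, we get for large $k$
$$
\int_0^1(f\1_{f>2^k})(w_r+\psi_r)\,dr\leq C2^{-k/(6000d)}(1+\Var\psi)+CV_k\sum_{n\geq n_0(k)}n^{-1/(7d)}\log n ,
$$
where $n$ runs over powers of $2$. Finally, $\Var\psi\leq1+2^{\gamma k}V_k$ and $\gamma<1/(6000d)$. So the right-hand side is $o(1)(V_k+2^{-\gamma k})$ as $k\to\infty$, uniformly in $\psi$.
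\end{proof}

\section{The proof of Theorem \ref{Th_Ld}}\label{Sec_Ld}
We begin with a bound valid for all solutions.

\begin{Lemma}\label{Lem_apriori}
Almost surely, for every $R$ there is a constant $C_R=C_R(w)$ with the following property. If $\psi$ is absolutely continuous, $\min_r|\psi_r|\leq R$, and $|\dot\psi_r|\leq f(w_r+\psi_r)$ for almost all $r$, then
$$
U_k:=\int_0^1|\dot\psi_r|\1_{|\dot\psi_r|>2^k}\,dr\leq C_R2^{-\gamma k/2}\qquad\text{for all }k\geq0 .
$$
\end{Lemma}
\begin{proof}
For large $c$ we have $f\1_{f>c}\in L^d$, so Theorem \ref{Th_occ} applies. Fix $\veps\leq1/2$ with $\veps2^\gamma/(2^{\gamma/2}-1)\leq1/2$. Take the corresponding $k_0$ so large that $2^{k_0}\geq c$ and $4^{k_0}>R+2^{k_0+1}+2$.

Consider the maximal interval around a minimum point of $|\psi|$ on which $|\psi|\leq4^{k_0}$. The variation $V$ of $\psi$ on it satisfies $V\leq2^{k_0}+\veps V+1$, so $V\leq2^{k_0+1}+2$. Hence this interval is all of $[0,1]$.

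For $k\geq k_0$, Theorem \ref{Th_occ} now gives
$$
U_k\leq\veps V_k(\psi)+2^{-\gamma k}\leq\veps\sum_{i=0}^{k-1}2^{-\gamma(k-i-1)}U_i+2\cdot2^{-\gamma k}.
$$
The assertion follows by induction on $k$, with $C_R=\max\{4,\,2^{\gamma k_0/2}(2^{k_0+1}+2)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_Ld}]
\emph{Existence.} Put $a^{(k)}=a\1_{|a|\leq2^k}$. We work on the event where Lemma \ref{Lem_apriori} holds and Remark \ref{Rem_cont} applies to all the functions $a^{(k)}$ and $|a^{(k)}|$. Given $s$ and $x$, consider the map
$$
\psi\mapsto x-w_s+\int_s^\cdot a^{(k)}(r,w_r+\psi_r)\,dr .
$$
It is a continuous self-map of the compact convex set of $2^k$-Lipschitz functions with $\psi_s=x-w_s$. By Schauder's theorem it has a fixed point $\psi^k$.

By Lemma \ref{Lem_apriori} the derivatives $\dot\psi^k$ are uniformly integrable. So a subsequence converges uniformly to an absolutely continuous $\psi$. For $j<i\leq k$,
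$$
\int_0^1\big(|a^{(i)}|-|a^{(j)}|\big)(r,w_r+\psi^k_r)\,dr\leq C_R2^{-\gamma j/2}.
$$
Letting $k\to\infty$ and then $i\to\infty$, we see that the integral of $|a|\1_{|a|>2^j}$ along $w+\psi$ obeys the same bound. The integrals of $a^{(j)}$ converge by Remark \ref{Rem_cont}. Letting $j\to\infty$, we conclude that $w+\psi$ is a solution.

\emph{Comparison with smooth flows.} Fix an integer $R$ and return to the notation of Section \ref{Sec_approx}. By Sobolev's inequality, for every $\veps>0$,
$$
\int f^2\zeta^2\leq\veps\int|\nabla\zeta|^2+C_{\veps,f}\int\zeta^2 .
$$
By Jensen's inequality, $|a_k(r,\cdot)|$ satisfies the same bound. So Lemma \ref{Lem_der} applies with $b=a_k$, $g=0$, $\kappa=0$, and for every even $m$,
\begin{equation}\label{eq_Sob}
\sup_k\E\int_D|\nabla\vp^k_{s,t}|^m\1_{D'}(\vp^k_{s,t})\,dx\leq C_{m,f}\sqrt{|D||D'|}.
\end{equation}
Let $\beta>0$. Take $D=B_{R+1}$, $D'=B_{M^2}$ and a large $m$. By Chebyshev's inequality and Proposition \ref{Prop_Morrey}, almost surely for large $k$,
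$$
|\vp^k_{s,t}(x)-\vp^k_{s,t}(y)|\leq M^\beta(|x-y|+\tau)
$$
for all grid points $s\leq t$ and all $x,y\in B_{R+1}$.

Let $X$ be a solution with values in $B_R$. By Lemma \ref{Lem_apriori}, $U_k(X)\leq CM^{-\gamma/2}$. From here on the constants may depend on $w$ and $R$, but not on $X$. Insert the last bound for $\vp^k$ into \eqref{eq_tel} and use Lemma \ref{Lem_step}. We get, for large $k$ and all $x\in B_R$,
\begin{equation}\label{eq_comp}
|\vp^k_{s,t}(x)-X_t|\leq CM^\beta\big(|x-X_s|+M^{-\gamma/2}\big).
\end{equation}
This was derived for grid points. It extends to all $s\leq t$, because on a time interval of length $h$ the difference between $X$ and a trajectory of $\vp^k$ changes by at most $2Mh+U_k(X)$.

\emph{Uniqueness and continuity.} By \eqref{eq_comp}, any two solutions with values in $B_R$ satisfy
$$
|X_t-Y_t|\leq CM^\beta\big(|X_s-Y_s|+M^{-\gamma/2}\big),\qquad s\leq t,
$$
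for all large $k$. Time reversal gives the same for $t\leq s$. Taking $\beta<\gamma/2$ and $k\to\infty$, we obtain uniqueness. Taking $M^{-\gamma/2}$ comparable with $|X_s-Y_s|$, we obtain H\"older continuity with exponent $1-2\beta/\gamma$, which is arbitrarily close to $1$.

By Lemma \ref{Lem_apriori}, the solutions that meet a given ball are uniformly bounded and equicontinuous. This yields joint continuity. The flow property follows from uniqueness, and $\vp_{t,s}$ is the inverse of $\vp_{s,t}$.

\emph{Differentiability.} Fix $s\leq t$ and a ball $D$. Consider the event that all solutions starting in $D$ at time $s$ stay in $B_R$. On it, \eqref{eq_comp} shows that $\vp^k_{s,t}\to\vp_{s,t}$ uniformly on $D$. By \eqref{eq_Sob} with $D'=B_{R+1}$ and Fatou's lemma, almost surely on this event a subsequence is bounded in $W^{1,m}(D)$. Hence $\vp_{s,t}\in W^{1,m}(D)$. These events exhaust the probability space as $R\to\infty$. The case $t\leq s$ follows by time reversal. A continuous function in $W^{1,m}_{loc}$ with $m>d$ is differentiable almost everywhere.
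\end{proof}

\section{Appendix: The proof of Lemma \ref{Lem_count}}
Let $O_u$ be the oscillation of $w$ on $[u,u+1]$. A \emph{chain} of length $l$ consists of integers $0\leq u_1<\dots<u_l<N$ with $u_{i+1}-u_i\geq\ell$, together with centres $y_1,\dots,y_l$ of balls of $H$. For a chain put
$$
m_i=u_{i+1}-u_i-1,\qquad\xi_i=y_{i+1}-y_i-(w_{u_{i+1}}-w_{u_i+1}).
$$
Let $Z_l$ be the sum, over all chains of length $l$, of the weights
$$
\prod_{i=1}^l\1_{A_{u_i}}e^{2O_{u_i}+3}\ \prod_{i=1}^{l-1}\exp\big\{-\mu(m_i+2)^{-1/7}|\xi_i|\big\}.
$$
The factors depend on increments of $w$ over disjoint intervals, so they are independent. By the Cauchy--Schwarz inequality, $\E\1_{A_u}e^{2O_u+3}\leq Cq^{1/2}$. For $m_i\geq1$ the density of $\xi_i$ is at most $m_i^{-d/2}$. Since $d\geq3$, for every $m_i\geq0$ we have
$$
\E\exp\big\{-\mu(m_i+2)^{-1/7}|\xi_i|\big\}\leq C\mu^{-d}(m_i+2)^{d/7-d/2}\leq C\mu^{-d}(m_i+2)^{-15/14}.
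$$
The sum of the last expression over $m_i\geq\ell-1$ is at most $C\mu^{-d}\ell^{-1/14}$. So for a suitable $C_0$,
$$
\E Z_l\leq CNn\big(Cnq^{1/2}\mu^{-d}\ell^{-1/14}\big)^{l-1}\leq CNn\,e^{-2(l-1)}.
$$
Thus $\E\sum_le^lZ_l\leq CNn$. Outside an event of probability $Cn/N$,
\begin{equation}\label{eq_Z}
Z_l\leq N^2e^{-l}\qquad\text{for all }l\geq1 .
\end{equation}

Now take any $\psi$, and let $\nu\geq1$ be the number of indices to be estimated. Every $\ell$-th of them, together with the centres of the visited balls, gives a chain of length $l\geq\nu/\ell$. Let $s_i\in[u_i,u_i+1]$ be the visiting times, and let $\Psi_i$ be the part of the integral $\Psi$ over $[s_i,s_{i+1}]$.

For $v\geq0$ and $\eta\in(0,1]$ we have $v\leq\eta+\eta^{-\gamma}v\min\{1,v^\gamma\}$. Take $\eta=1/(m_i+2)$ and integrate. Since $s_{i+1}-s_i\leq m_i+2$ and $\gamma\leq1/7$,
$$
|\psi_{s_{i+1}}-\psi_{s_i}|\leq1+(m_i+2)^{1/7}\Psi_i .
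$$
On the other hand, $|w_{s_i}+\psi_{s_i}-y_i|\leq1$ for every $i$, so that
$$
|\xi_i|\leq|\psi_{s_{i+1}}-\psi_{s_i}|+2+O_{u_i}+O_{u_{i+1}}.
$$
Hence $(m_i+2)^{-1/7}|\xi_i|\leq\Psi_i+3+O_{u_i}+O_{u_{i+1}}$. As $\mu\leq1$, the weight of this chain is at least $e^{-\mu\Psi}$. By \eqref{eq_Z}, $l\leq\mu\Psi+2\log N$, which is the required bound.\qed

\end{document}
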